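\documentclass[leqno,11pt,a4paper]{amsart}
\usepackage[margin=2.4cm]{geometry}
\usepackage{amssymb,hyperref}
\newtheorem{main}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\newtheorem{setup}[theorem]{Setup}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cC}{\mathcal C}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\rot}{\operatorname{rot}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\CZ}{\operatorname{CZ}}

\title{A Weyl Law For Reeb Chords}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that Reeb chords determine contact volume. Given a closed connected contact $3$-manifold $(Y,\lambda)$, let $\ell_g$ be the supremum of the length of the shortest Reeb chord over all connected Legendrian graphs of genus at least $g$. We prove that $2g\ell_g^2$ converges to the volume of $(Y,\lambda)$, with no hypothesis on the contact structure or on the Reeb flow. The proof rests on
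\begin{itemize}
\item an existence theorem for holomorphic curves through points that depend on the curve.
\item a degeneration of these curves to divisors on a closed Riemann surface.
\item a topological analogue of Clifford's theorem, which yields the sharp constant.
\end{itemize}
The law also holds for bounded regions in any contact $3$-manifold.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Much of what is known about Reeb flows in dimension three comes from embedded contact homology (ECH) \cite{Hnotes}. Two of its landmarks are the proof of the Arnold chord conjecture by Hutchings--Taubes \cite{HT1,HT2}, and the Weyl law of Cristofaro-Gardiner--Hutchings--Ramos \cite{CGHR}, which recovers the contact volume from lengths of closed Reeb orbits.

Chaidez--Edtmair--Wang--Yao--Zhao \cite{LECH} have extended ECH to a theory in which Reeb chords appear alongside closed orbits. This raises the question of whether chords obey a Weyl law of their own. The purpose of this paper is to prove one. Its statement involves no Floer theory.

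\subsection{Standard Weyl Law} We first recall the story for closed orbits. Let $Y$ be a closed connected $3$-manifold with a contact form $\lambda$, contact structure $\xi$, Reeb vector field $R$ and Reeb flow $\phi^t$. We write $\vol(Y,\lambda)=\int_Y\lambda\wedge d\lambda$. All Floer groups have $\Z/2$ coefficients.

The group $ECH(Y,\xi,H)$ is the homology of a complex generated by orbit sets in the class $H\in H_1(Y)$. It has an endomorphism $U$ of degree $-2$. A non-zero class $\sigma$ has a \emph{spectral invariant} $c_\sigma(\lambda)$, the least action needed to represent it. This number is $C^0$-continuous in the conformal factor of $\lambda$, which defines it for degenerate forms, and $c_\sigma(f\lambda)\le c_\sigma(\lambda)$ if $f\le 1$. See \cite{Hnotes} and \cite[\S2]{Irie}.

\begin{theorem}[ECH Weyl Law]\label{thm:ech} \cite{CGHR}, \cite[\S2]{CGHP}
If $c_1(\xi)+2\operatorname{PD}(H)$ is torsion, then there are non-zero homogeneous classes $\sigma_0,\sigma_1,\dots$ in $ECH(Y,\xi,H)$ with $U\sigma_{k+1}=\sigma_k$. They satisfy
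\[\lim_{k\to\infty}\frac{c_{\sigma_k}(\lambda)^2}{2k}=\vol(Y,\lambda).\]
\end{theorem}

\subsection{Legendrian Weyl Law And Main Results} We now turn to chords. For a subset $X\subset Y$, the length of the shortest Reeb chord of $X$ is
\[\ell(X):=\inf\{T>0\;:\;\phi^T(X)\cap X\neq\emptyset\}\in[0,\infty].\]

\subsubsection{Legendrian Graphs} A \emph{Legendrian graph} $\Gamma$ is a finite union of smooth embedded Legendrian arcs that meet only at their endpoints, where they have distinct tangent rays. The orientation of $\xi$ cyclically orders the edges at each vertex. Thus $\Gamma$ thickens to an oriented surface with boundary, and the \emph{genus} of $\Gamma$ is the genus of this surface.

\begin{definition} For an open set $V$ in a contact $3$-manifold, let
\[\ell_g(V,\lambda):=\sup\{\ell(\Gamma)\;:\;\Gamma\subset V\text{ is a connected Legendrian graph of genus at least }g\}.\]
\end{definition}

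\begin{main}[Legendrian Weyl Law]\label{thm:weyl}
Every closed connected contact $3$-manifold $(Y,\lambda)$ satisfies
\[\lim_{g\to\infty}2g\cdot\ell_g(Y,\lambda)^2=\vol(Y,\lambda).\]
\end{main}

The substance of Theorem \ref{thm:weyl} is the upper bound. It says that every connected Legendrian graph of genus $g$, however long and however knotted, has a Reeb chord of length at most $(1+o(1))\sqrt{\vol/2g}$. The error is independent of the graph, and the constant cannot be improved on any contact manifold.

\begin{example}[Round Sphere] Normalize the standard form on $S^3\subset\mathbb C^2$ to have period $1$ and volume $1$. The Legendrian graph $\{z_1^d,z_2^d\in[0,1]\}$ studied in \cite{OS} is a complete bipartite graph $K_{d,d}$. Its genus is $(d-1)(d-2)/2$ and its shortest chord has length $1/d$.
\end{example}

There is also a local form of the theorem. It applies, for instance, to a bounded region in $\R^3$, or to the interior of a convex sutured manifold as in \cite{LECH}, viewed inside its completion.

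\begin{main}[Local Weyl Law]\label{thm:local}
Let $(M,\lambda)$ be a contact $3$-manifold without boundary. Let $V\subset M$ be a non-empty connected open set whose closure is compact and whose frontier has measure zero. Then
\[\lim_{g\to\infty}2g\cdot\ell_g(V,\lambda)^2=\vol(V,\lambda).\]
\end{main}

\subsubsection{Liouville Sections} We prove the upper bound for the following class of partial surfaces of section, for which $\ell$ is the shortest return time.

\begin{definition} A \emph{Liouville section} is a compact connected embedded surface $S\subset Y$, transverse to $R$ and oriented by $d\lambda$, such that $\lambda$ is positive on $\partial S$.
\end{definition}

The link with ECH is a non-asymptotic inequality. Suppose that $c_1(\xi)$ is torsion. Fix a metric on $\xi$ and a nowhere zero section of a complex tensor power of $\xi$. The roots of this section are local reference directions, so we can measure the total angle through which the linearized flow turns a vector in $\xi$. Let $\pi\cdot\rot(\lambda)$ be the largest absolute value of this angle along trajectories of length at most $1$. The number $\rot(\lambda)$ is $C^\infty$-continuous in the contact form for $\xi$.

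\begin{main}[Spectral Inequality]\label{thm:spectral}
Suppose that $c_1(\xi)$ is torsion. Let $k\ge1$ and let $\sigma\in ECH(Y,\xi,0)$ satisfy $U^k\sigma\ne0$. If $S$ is a Liouville section of genus
\[g>k+1+b_1(Y)+\rot(\lambda)\cdot c_\sigma(\lambda),\]
then $2k\cdot\ell(S)\le c_\sigma(\lambda)$.
\end{main}

Here is the idea. If $\ell<\ell(S)$, then the flow embeds a tower $S\times[0,\ell]$ in $Y$. The class $\sigma$ provides a holomorphic curve with action about $c_\sigma$ and genus at most about $k$, passing through $k$ points over this tower. We degenerate the almost complex structure so that $S$ closes up to a Riemann surface of genus $g$. The curve has too little genus to cover this surface. It therefore converges to a family of divisors, of some degree $m$, and we show that $m\ell\le c_\sigma$.

Fixed point constraints give $m\ge k$, which loses a factor of $4$ in Theorem \ref{thm:weyl}. Instead, we place one point in each of $k$ handles of $S$ and let its position depend on a linking number of the curve. The dependence is designed so that a divisor with just one point in the handle always misses the constraint. This gives $m\ge2k$, the inequality in Clifford's theorem on special divisors.

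\begin{remark}[Previous Work] Mohnke \cite{Mohnke} bounded the shortest chord of a Legendrian in the boundary of a subcritical Stein domain. For knots in a general contact $3$-manifold, chords exist by \cite{HT1,HT2}. See \cite{Birkhoff} for multiplicity and \cite{Shelukhin} for the question of uniform length bounds. The closest earlier results are the Legendrian barriers of Opshtein--Schlenk \cite{OS} and Opshtein \cite{Op}. These are particular Legendrian complexes, in star-shaped hypersurfaces and prequantization bundles, that force other Legendrians to have short chords. Our upper bound concerns arbitrary graphs in arbitrary contact $3$-manifolds.

Several ideas in the proof are borrowed. Curves through many points underlie Hutchings' elementary spectral invariants \cite{Helem}, and genus bounds coming from the ECH index are exploited in \cite{Hbeyond,CGHP,CGP}. Almost complex structures pulled back from a Stein surface appear in \cite{CGHH,LECH}. The area estimate in \S\ref{sec:degeneration} follows Ahlfors \cite{Ahlfors}. The moving constraints were suggested by Macdonald's relations in the cohomology of a symmetric product \cite{Mac}. Surgery on closed orbits is used to make $c_1$ torsion in \cite{Two}, for flows with finitely many orbits.
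\end{remark}

\subsection{Future Directions} Our argument needs a single component of large genus, and it says nothing about links. The following question is a contact analogue of the packing problem for integral Lagrangian tori \cite{HK}. We have not been able to answer it.

\begin{question} Does every $N$-component Legendrian link in $(Y,\lambda)$ have a chord of length $O(N^{-1/2})$? If so, what is the optimal constant?
\end{question}

We also neither use nor prove the conjectured invariance of Legendrian ECH \cite{LECH}. It would be interesting to realize the chords found here as spectral invariants of a version of that theory for graphs.

\section{Liouville Sections}\label{sec:sections}

In this section, we thicken graphs to Liouville sections and build holomorphic coordinates over their towers. We will use one observation repeatedly. Let $S$ be a compact surface transverse to $R$ with $\ell(S)>\ell+2\epsilon$, and let $\psi:S\to(-\epsilon,\epsilon)$ be smooth. Then the \emph{shift} $y\mapsto\phi^{\psi(y)}(y)$ is an embedding transverse to $R$, it pulls $\lambda$ back to $\lambda|_S+d\psi$, and its image $S'$ has $\ell(S')>\ell$.

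\subsection{Ribbons} We start with the passage from graphs to surfaces.

\begin{lemma}[Ribbon]\label{lem:ribbon}
Let $\Gamma$ be a connected Legendrian graph and let $0<\ell<\ell(\Gamma)$. Then there is a Liouville section $S$ of the same genus with $\ell(S)>\ell$.
\end{lemma}

\begin{proof} Fix $\epsilon>0$ with $\ell+20\epsilon<\ell(\Gamma)$. Choose a small disk through each vertex that is tangent to $\xi$ there. Push the ends of the edges into these disks along the flow, by times less than $\epsilon$. The resulting graph $\Gamma'$ has $\ell(\Gamma')>\ell+18\epsilon$, and the integral of $\lambda$ over any path in $\Gamma'$ is less than $2\epsilon$ in absolute value.

Join the disks by bands along the edges to obtain a surface transverse to $R$. Let $S_0$ be a thin regular neighborhood of $\Gamma'$ in this surface. It has the genus of $\Gamma$. The flow map $S_0\times\R\to Y$ is a local diffeomorphism, so $\ell(S_0)>\ell+18\epsilon$ when $S_0$ is thin. By Stokes' theorem, we may also assume that the integral of $\lambda$ over any arc of $\partial S_0$ is less than $3\epsilon$ in absolute value.

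The integral $p$ of $\lambda$ over a component of $\partial S_0$ is positive, since it is the area between that component and $\Gamma'$. Parametrize the component by $\tau\in\R/\Z$ and set $\psi(\tau)=p\tau-\int_0^\tau\lambda$. Then $|\psi|<6\epsilon$ and $\lambda+d\psi=p\,d\tau$ is positive. Extend $\psi$ over $S_0$ with the same bound, and let $S$ be the shift of $S_0$ by $\psi$.
\end{proof}

\begin{lemma}[Avoidance]\label{lem:avoid}
Let $S$ be a Liouville section with $\ell(S)>\ell$ and let $B$ be a finite union of closed orbits. Then there is a Liouville section $S'$ diffeomorphic to $S$, disjoint from $B$, with $\ell(S')>\ell$.
\end{lemma}

\begin{proof} Let $S_\tau\subset S$ be the image of $S$ under the Liouville flow of $\lambda|_S$ for time $-\tau$. These Liouville sections shrink to a compact set $K\subset\operatorname{int}S$ of measure zero. Since $B\cap S$ is finite, there is a Hamiltonian diffeomorphism $\chi$, supported in $\operatorname{int}S$ and arbitrarily $C^\infty$-close to the identity, with $\chi(K)\cap B=\emptyset$. We have $\chi^*\lambda=\lambda+d\psi$ on $S$ with $\psi$ small. For large $\tau$, let $S'$ be the image of $S_\tau$ under $y\mapsto\phi^{-\psi(y)}(\chi(y))$.
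\end{proof}

\subsection{Model Towers}\label{subsec:towers} Let $S$ be a Liouville section of genus $g$ with $\ell(S)>\ell>0$. Fix a closed Riemann surface $(\bar\Sigma,j)$ of genus $g$. Let $\Sigma\subset\bar\Sigma$ be the complement of one point for each component of $\partial S$. On each end of $\Sigma$ we use a holomorphic coordinate $u+iv$, where $v\in\R/\Z$ and $u\to\infty$ at the puncture. We write $\{u\le a\}$ for the complement of the regions where $u>a$.

\begin{lemma}[Model Tower]\label{lem:tower}
For all large $n$ there are numbers $a_n<b_n$ with $a_n\to\infty$, a function $f_n$ on $\Sigma_n:=\{u\le b_n\}$ and an embedding $\iota_n:\Sigma_n\times[0,\ell]_t\to Y$ with the following properties.
\begin{itemize}
\item[(a)] $\iota_n^*\lambda=dt+\beta_n$, where $\beta_n=-df_n\circ j$ and $d\beta_n>0$.
\item[(b)] $\sup|f_n|\to0$ and $df_n\wedge\beta_n\le\frac1n d\beta_n$.
\item[(c)] On the cylinders $a_n\le u\le b_n$, the function $f_n$ is given by a single increasing function of $u$, and $f_n(b_n)-f_n(a_n)\ge\frac12n^{-1/4}$.
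\item[(d)] The image $\mathcal T$ of $\iota_n$ and the induced map $H_1(\Sigma)\to H_1(Y)$ do not depend on $n$. Every trajectory through $\mathcal T$ meets $S$.
\end{itemize}
\end{lemma}

\begin{proof} Solving the Poisson equation on $\bar\Sigma$ gives a strictly subharmonic function on $\Sigma$ that is $u+O(1)$ on the ends. On each end, take its regularized maximum with $e^u-C$ for large $C$. After translating $u$, we obtain a strictly subharmonic function $f$ such that $\beta=-df\circ j$ equals $pe^u\,dv$ for $u\ge-1$, where $p>0$ is a constant. Let $\Sigma_0=\{u\le0\}$.

The Liouville forms on a compact oriented surface form a convex set. Hence $(\Sigma,\beta)$ is exact symplectomorphic to the completion of $(S,\lambda)$ \cite[Prop.~11.8]{CE}. Composing with the Liouville flow of this completion for a large negative time $-\tau$ gives an embedding $\Sigma_0\to S$ that pulls $\lambda$ back to $e^{-\tau}(\beta+d\psi)$, with $\psi$ independent of $\tau$. We shift by $-e^{-\tau}\psi$ and multiply $f,\beta$ and $p$ by $e^{-\tau}$. For large $\tau$, the Reeb flow then gives an embedding
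\[\iota:\Sigma_0\times[0,\ell]\to Y\qquad\text{with}\qquad\iota^*\lambda=dt+\beta.\]

Now let $\delta_n=\exp(-n^{3/4})$. For large $n$, there is an increasing function $\kappa_n:[-1,b_n]\to(0,p]$ with
\[\kappa_n(u)=\delta_npe^u\ \text{ for }u\le0,\qquad\kappa_n(b_n)=p,\qquad\kappa_n'\ge n\kappa_n^2,\]
where the last inequality is an equality once $\kappa_n\ge2\delta_np$. Let $f_n=\delta_nf$ on $\Sigma_0$, and extend it over the ends by $df_n=\kappa_n\,du$. Thus $\beta_n=\kappa_n\,dv$ on the ends.

Define a diffeomorphism $\Sigma_n\to\Sigma_0$ using the Liouville flow of $\beta$. A point of $\Sigma_0$ is flowed for time $\log\delta_n$, and a point $(u,v)$ with $u\ge0$ is sent to the result of flowing $(0,v)$ for time $\log(\kappa_n(u)/p)$. This map pulls $\beta$ back to $\beta_n$. Composing it with $\iota$ gives $\iota_n$, and proves (a) and (d).

The second claim of (b) holds on $\Sigma_0$ since $n\delta_n\to0$, and on the ends since $\kappa_n^2\le\kappa_n'/n$. The first holds since
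\[\int_0^{b_n}\kappa_n\,du\le\frac1n\int_0^{b_n}\frac{\kappa_n'}{\kappa_n}\,du=n^{-1/4}.\]
Finally, define $a_n$ by $\kappa_n(a_n)=4\delta_np$. Then $a_n\ge(4n\delta_np)^{-1}\to\infty$ and $f_n(b_n)-f_n(a_n)=(n^{3/4}-\log4)/n$. This proves (c).
\end{proof}

An almost complex structure $J$ on $\R_s\times Y$ is \emph{adapted} if it is $\R$-invariant, sends $\partial_s$ to $R$ and rotates $\xi$ positively. We call it \emph{$n$-standard} if, in addition, its restriction to $\xi$ over $\mathcal T$ is the pullback of $j$ by the projection $y:\Sigma_n\times[0,\ell]\to\Sigma_n$. In this case $y$ is $J$-holomorphic. Since $-ds\circ J=\lambda$, the function $x=s-f_n(y)$ satisfies $-dx\circ J=dt$. Thus, with $w=x+it$, we have a biholomorphism
\begin{equation}\label{eq:coords}
(y,w):\R\times\mathcal T\longrightarrow\Sigma_n\times\{0\le\operatorname{Im}w\le\ell\}.
\end{equation}

\section{$J$-Holomorphic Currents With Moving Constraints}\label{sec:currents}

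In this section, we produce the holomorphic curves used in the proof. A \emph{$J$-holomorphic current} is a finite sum, with positive integer multiplicities, of connected somewhere injective finite energy curves in $\R\times Y$. We call these curves its \emph{components}. Its \emph{action} is the total action of its positive ends.

\begin{setup}\label{setup} We fix the following for this section and the next.
\begin{itemize}
\item[(a)] A non-degenerate contact form $\lambda$ on $Y$ such that $c_1(\xi)$ is torsion.
\item[(b)] An integer $k\ge1$ and a class $\sigma\in ECH(Y,\xi,0)$ with $U^k\sigma\neq0$.
\item[(c)] A number $L>c_\sigma(\lambda)$ that is not the action of an orbit set.
\end{itemize}
\end{setup}

\subsection{Seiberg--Witten Background} We use Taubes' isomorphism between $ECH(Y,\xi,0)$ and $\widehat{HM}^{-*}(Y,\mathfrak s_\xi)$. It is constructed with \emph{$L$-flat} pairs $(\lambda',J)$, meaning pairs that have a standard form near the orbits of action less than $L$. There is an $L$-flat approximation $(\lambda',J)$ in which $\lambda'=\lambda$ outside arbitrarily small tubular neighborhoods of these orbits. Below action $L$, the two forms have the same orbits, actions and Conley--Zehnder indices. The pair remains $L$-flat if $J$ is changed outside the neighborhoods. See \cite[I, Prop.~2.5]{Taubes} and \cite[\S3]{HT2}.

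Fix such a pair. Consider Taubes' Seiberg--Witten equations with a large parameter $r$ and small generic perturbations. A configuration consists of a connection $A$ on a trivial line bundle and a spinor, whose first component $\alpha$ is a section of that bundle. Solutions on $\R\times Y$ that converge at both ends are called \emph{instantons}. We call a solution on $Y$ \emph{low} if its energy is less than $2\pi L$. We need three facts.

\begin{itemize}
\item[(SW1)] (Filtration) For large $r$, the low solutions are irreducible and correspond to the null-homologous ECH generators of action less than $L$. They span a subcomplex of $\widehat{CM}^*$ that contains a cocycle representing $\sigma$. If a broken instanton of total index at most $2k$ has a low positive limit, then all of its limits are low, and its index is the ECH index between the corresponding generators. See \cite[I, \S4 and III]{Taubes} and \cite[\S\S2--3, Prop.~7.1]{HT2}.

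\item[(SW2)] (Compactness) Take a sequence of instantons of index at most $2k$ with low limits and with $r\to\infty$. A subsequence converges to a broken $J$-holomorphic current between the corresponding generators. On compact sets, the limit is a current $\cC$ that is either a translate of a level or a union of trivial cylinders over one of the intervening or limiting orbit sets. Limits of zeros of $\alpha$ lie on $\cC$, and
\[\frac{i}{2\pi}\int F_{\hat A}\wedge\eta\longrightarrow\int_{\cC}\eta\]
for every compactly supported $2$-form $\eta$. Here $\hat A$ is Taubes' modification of $A$, which is a smooth gauge equivariant function of $(A,\alpha)$. See \cite[IV, \S\S4--5, especially Prop.~5.5]{Taubes} and \cite[\S7]{HT2}.

\item[(SW3)] (Module Structure) Let $N=[-s_0,s_0]\times Y$ and let $\mathcal B$ be the blown-up space of configurations on $N$ modulo gauge. A \v Cech cocycle of degree $2k$ on $\mathcal B$ defines an endomorphism of $\widehat{CM}^*$, by evaluation on the compactified $2k$-dimensional moduli spaces of instantons (not divided by translation). The map on cohomology depends only on the class of the cocycle. Let $\mathcal L\to\mathcal B\times N$ be the universal line bundle, of which $\alpha$ defines a section. For any $q\in N$, the class $c_1(\mathcal L|_{\mathcal B\times q})^k$ induces $U^k$. See \cite[\S\S23--25]{KM} and \cite[V]{Taubes}.
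\end{itemize}

\subsection{Moving Constraints} The next result says that point constraints may be allowed to depend on the curve, as long as they do so through a contractible space.

\begin{proposition}[Moving Constraints]\label{prop:moving}
Let $\eta_1,\dots,\eta_k$ be compactly supported $2$-forms on $\R\times Y$. Let $p_1,\dots,p_k:\R\to\R\times Y$ be smooth maps with relatively compact images. Then there is a $J$-holomorphic current $\cC$ of action less than $L$, between null-homologous orbit sets, such that
\[p_i\Big(\int_{\cC}\eta_i\Big)\in\cC\qquad\text{for }i=1,\dots,k.\]
It is either a union of trivial cylinders or a level of a broken current with action less than $L$ and ECH index at most $2k$.
\end{proposition}

\begin{proof} Choose $N$ so that its interior contains the supports of the $\eta_i$ and the closures of the images of the $p_i$. Define $h_i:\mathcal B\to\R$ by $h_i=\frac{\sqrt{-1}}{2\pi}\int F_{\hat A}\wedge\eta_i$. Let $\mathcal L_i$ be the pullback of $\mathcal L$ by the map
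\[\mathcal B\to\mathcal B\times N,\qquad\mathfrak d\mapsto\big(\mathfrak d,\,p_i(h_i(\mathfrak d))\big).\]
The map $p_i\circ h_i$ is null-homotopic. Therefore the Euler class of $\mathcal V=\mathcal L_1\oplus\dots\oplus\mathcal L_k$ induces $U^k$, by (SW3). Evaluating $\alpha$ at the points $p_i(h_i(\mathfrak d))$ gives a section of $\mathcal V$.

Fix a large $r$. Let $\mathcal K\subset\mathcal B$ be the image of the compactified $2k$-dimensional moduli spaces with low positive limit. This set is compact. By (SW1), it consists of restrictions to $N$ of instantons with low limits and index at most $2k$. Suppose that our section has no zero on $\mathcal K$. Then the Euler class of $\mathcal V$ is represented by a cocycle that vanishes near $\mathcal K$. The resulting chain map is zero on the subcomplex of low solutions. Hence $U^k\sigma=0$, which is a contradiction.

For each large $r$, we thus have an instanton $\mathfrak d_r$ with low limits and index at most $2k$ such that $\alpha$ vanishes at each $p_i(h_i(\mathfrak d_r))$. Let $r\to\infty$ and apply (SW2). Along a subsequence, $h_i(\mathfrak d_r)\to\int_{\cC}\eta_i$, and the limits of the zeros lie on $\cC$. The index bound follows from (SW1).
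\end{proof}

\subsection{Genus Bound} Call $J$ \emph{regular} if every non-trivial connected somewhere injective curve of action less than $L$ has positive Fredholm index.

\begin{lemma}[Genus Bound]\label{lem:genus}
If $J$ is regular, then every component of the current in Proposition \ref{prop:moving} has genus at most $k+1+\rot(\lambda)L$.
\end{lemma}

\begin{proof} The ECH index of a current is at least the sum of the Fredholm indices of its components, counted with multiplicity \cite[proof of Prop.~3.7]{Hnotes}. The ECH index is also additive over levels. By regularity, every component $C$ therefore has $\ind(C)\le2k$.

We compute Conley--Zehnder indices using the reference directions that define $\rot(\lambda)$. They are then rational numbers, and the relative Chern term in the index formula vanishes. The index of an orbit differs from twice its rotation number by at most $1$. So an orbit $\gamma$ of action $T<L$ has $|\CZ(\gamma)|\le1+\rot(\lambda)T$. If $C$ has $e$ ends, it follows that
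\[\ind(C)=2\operatorname{genus}(C)-2+e+\sum\CZ(\gamma^+)-\sum\CZ(\gamma^-)\ge2\operatorname{genus}(C)-2-2\rot(\lambda)L.\qedhere\]
\end{proof}

\section{Degeneration And The Spectral Inequality}\label{sec:degeneration}

In this section, we prove Theorem \ref{thm:spectral}. In addition to Setup \ref{setup}, fix a Liouville section $S$ that misses all orbits of action less than $L$, with $\ell(S)>\ell>0$ and with genus
\begin{equation}\label{eq:genus} g>k+1+b_1(Y)+\rot(\lambda)L.\end{equation}
In particular $g\ge2$, and we give $\bar\Sigma$ its hyperbolic metric and area form $\omega$.

The tower $\mathcal T$ of Lemma \ref{lem:tower} misses the same orbits. Choose the $L$-flat approximation using closed tubular neighborhoods that are disjoint from each other and from $\mathcal T$. For each large $n$, choose an adapted $J_n$ that is $L$-flat, $n$-standard and regular. To see that this is possible, note that a connected curve lying over one of the neighborhoods has zero $d\lambda'$-energy, and so is trivial. Thus every non-trivial curve of action less than $L$ passes over the open set where $J_n$ is unconstrained, and a generic choice there is regular \cite[Lecture 8]{Wendl}.

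\subsection{An Area Inequality} We begin with a standard consequence of geodesic straightening.

\begin{lemma}\label{lem:area}
Let $F$ be a compact oriented surface of total genus $G$ with $b$ boundary components. Any piecewise smooth map $y:F\to\bar\Sigma$ satisfies
\[\Big|\int_Fy^*\omega\Big|\le4\pi(G+b)+\operatorname{length}(y|_{\partial F}).\]
\end{lemma}

\begin{proof} Spheres contribute zero. Cut each other component into triangles, using one interior vertex and one vertex on each boundary circle. This takes at most $4(G+b)$ triangles. Homotope $y$, fixing the vertices, so that all triangles become geodesic. Each then has area less than $\pi$.

The homotopy changes the integral by the signed areas between the lifts of the boundary loops to the hyperbolic plane and their geodesic chords. In polar coordinates about the initial point of such a lift, $\omega$ has the primitive $(\cosh\rho-1)\,d\vartheta$. It has norm less than $1$ and vanishes on the chord. So each of these areas is at most the length of the loop.
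\end{proof}

\subsection{Compactness} Let $Q=(-1,1)+i(0,\ell)\subset\mathbb C$. Through (\ref{eq:coords}), a $J_n$-holomorphic current restricts to an effective divisor in $\operatorname{int}(\Sigma_n)\times Q$. These sets exhaust $\Sigma\times Q$.

\begin{proposition}[Compactness]\label{prop:compact}
Let $\cC_n$ be $J_n$-holomorphic currents of action less than $L$ whose components have genus less than $g$. After passing to a subsequence, their restrictions converge on $\Sigma\times Q$, as currents and as sets, to an effective divisor $Z$ with the following properties.
\begin{itemize}
\item[(a)] $Z$ extends to $\bar\Sigma\times Q$ and contains no fiber $\bar\Sigma\times\{w\}$.
\item[(b)] The intersection number $m$ of $Z$ with these fibers satisfies $m\ell\le L$.
\end{itemize}
\end{proposition}

\begin{proof} We regard $\cC_n$ as a map from a smooth surface, repeating each component according to its multiplicity. Each component has a positive end, so the number of components is bounded. Hence the total genus is at most some $G$ independent of $n$.

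\vspace{3pt}

{\bf Step 1: Area In $Q$.} By Stokes' theorem, $\int_{\cC_n}d\lambda'\le L$, and the integral of $\lambda'$ over any regular level of $s$ is at most $L$. Let $\|\cdot\|$ denote the conformally invariant $L^2$-norm of $1$-forms on the part of $\cC_n$ in $\Sigma_n\times Q$. On this part $|s|\le1+o(1)$. Both $ds\wedge\lambda'$ and $d\lambda'$ are non-negative on $\cC_n$, so Lemma \ref{lem:tower}(b) gives
\[\|ds\|^2=\int ds\wedge\lambda\le2L+o(1)\qquad\text{and}\qquad\|df_n\|^2=\int df_n\wedge\beta_n\le\frac Ln.\]
Since $x=s-f_n$, we obtain
\begin{equation}\label{eq:vertical}\int_{\cC_n\cap(\Sigma_n\times Q)}dx\wedge dt=\|dx\|^2\le2L+o(1).\end{equation}

{\bf Step 2: A Short Slice.} For $a\in[a_n,b_n]$, let $E_n(a)$ be the part of $\cC_n$ in $\{u=a\}\times Q$. By the coarea formula and the Cauchy--Schwarz inequality,
\[\int_{a_n}^{b_n}\operatorname{length}(w|_{E_n(a)})\,f_n'(a)\,da\le\|dx\|\cdot\|df_n\|=O(n^{-1/2}).\]
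By Lemma \ref{lem:tower}(c), there is a regular value $u_n\in(a_n,b_n)$ of $u$ on $\cC_n$ such that
\begin{equation}\label{eq:slice}\operatorname{length}(w|_{E_n(u_n)})=O(n^{-1/4}).\end{equation}

{\bf Step 3: Area In $\bar\Sigma$.} Let $\zeta$ be a conformal map from $Q$ to the unit disk. Let $F_n(\rho)$ be the part of $\cC_n$ in $\{u\le u_n\}\times\{|\zeta|\le\rho\}$, and let
\[\mathcal A_n(\rho)=\int_{F_n(\rho)}y^*\omega.\]
We claim that $\mathcal A_n(\rho_0)$ is bounded in $n$ for each $\rho_0\in(0,1)$.

Fix $\rho_1\in(\rho_0,1)$. By (\ref{eq:slice}), the set of $\rho\in[\rho_0,\rho_1]$ attained by $|\zeta|$ on $E_n(u_n)$ has measure tending to zero. For almost every other $\rho$, the surface $F_n(\rho)$ is compact and has two kinds of boundary circles. Those of the first kind cover the circles $u=u_n$. Those of the second kind cover the circle $|\zeta|=\rho$, with some total degree $m_n(\rho)$. By (\ref{eq:vertical}), the integral of $m_n$ over these radii is bounded. So there is a constant $m_0$ such that, for large $n$, those radii with $m_n(\rho)\le m_0$ form a set $I_n$ of measure at least $(\rho_1-\rho_0)/2$.

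Let $\rho\in I_n$. Cap each circle of the first kind with a disk, mapped as a branched cover onto the disk $u\ge u_n$ about the corresponding puncture. This does not change the genus and does not decrease the area. At most $m_0$ boundary circles remain. Let $\Lambda_n(\rho)$ be the length of their image under $y$. By Lemma \ref{lem:area} and the Cauchy--Schwarz inequality, for almost every $\rho\in I_n$,
\[\mathcal A_n(\rho)\le4\pi(G+m_0)+\Lambda_n(\rho)\qquad\text{and}\qquad\Lambda_n(\rho)^2\le2\pi m_0\,\mathcal A_n'(\rho).\]
Suppose that $\mathcal A_n(\rho_0)\ge8\pi(G+m_0)$. Then $\mathcal A_n^2\le8\pi m_0\,\mathcal A_n'$ almost everywhere on $I_n$. As $\mathcal A_n$ is non-decreasing,
\[\frac1{\mathcal A_n(\rho_0)}\ge\int_{I_n}\frac{\mathcal A_n'}{\mathcal A_n^2}\,d\rho\ge\frac{\rho_1-\rho_0}{16\pi m_0}.\]
This proves the claim.

\vspace{3pt}

{\bf Step 4: The Limit.} By Steps 1 and 3, the part of $\cC_n$ in $\{u\le u_n\}\times Q$ has bounded area over each compact subset of $Q$. Moreover $u_n\to\infty$. We apply two theorems of Bishop \cite{Bishop,Chirka}. First, divisors with locally bounded area have a subsequence that converges to a divisor, as currents and as sets. This gives $Z$ on $\Sigma\times Q$. Second, a divisor with locally finite area near an analytic subset extends across it. So $Z$ extends to $\bar\Sigma\times Q$.

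Suppose that $Z$ contains $\bar\Sigma\times\{w_0\}$. The other components of $Z$ meet this fiber in a finite set. Choose a compact connected subsurface $\Sigma'\subset\Sigma$ of genus $g$ that avoids this set. For a small closed disk $D$ about $w_0$, the divisor $Z$ misses $\Sigma'\times\partial D$. For large $n$, the current $\cC_n$ then misses $\Sigma'\times\partial D$ and meets the interior of $\Sigma'\times D$. So an open subset of a component of $\cC_n$ is a proper branched cover of $\operatorname{int}\Sigma'$. Pullback by such a cover multiplies the cup product on $H^1_c$ by the degree, so this component has genus at least $g$. This contradiction proves (a).

By (a), the projection $Z\to Q$ is a branched cover of some degree $m\ge0$. By (\ref{eq:vertical}),
\[2\ell m=\int_Zdx\wedge dt\le2L.\qedhere\]
\end{proof}

\subsection{Two Points In Each Handle} We now choose the constraints.

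Fix a subsurface of $\Sigma$ with genus $g$ and connected boundary. Intersect a Lagrangian subspace of its rational homology with the kernel of the map to $H_1(Y;\mathbb Q)$. The result is an isotropic subspace of dimension at least $g-b_1(Y)\ge k$. A basis of its integer points extends to a symplectic basis, and any symplectic basis is realized by simple closed curves in standard position. Thus there are disjoint compact one-holed tori $H_1,\dots,H_k\subset\Sigma$ and simple closed curves $\mathsf a_i,\mathsf b_i\subset\operatorname{int}H_i$ such that $\mathsf a_i$ crosses $\mathsf b_i$ once and $\mathsf b_i$ is rationally null-homologous in $Y$.

Let $\theta_i:\Sigma\to\R/\Z$ be a smooth map that is zero outside an annular neighborhood of $\mathsf b_i$ in $\operatorname{int}H_i$ and winds once across this annulus. We arrange that $\theta_i$ is monotone on $\mathsf a_i$, and that each non-zero value is regular with preimage a circle. Parametrize $\mathsf a_i$ by $\R/\Z$ so that $\theta_i(\mathsf a_i(\tau))$ is within $1/4$ of $\tau$, and let $e_i(h)=\mathsf a_i(h+\frac12)$. Then
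\begin{equation}\label{eq:dodge}\operatorname{dist}_{\R/\Z}\big(\theta_i(e_i(h)),h\big)\ge\tfrac14\qquad\text{for all }h\in\R.\end{equation}

Let $w_*$ be the center of $Q$ and let $D_n$ be the closed disk of radius $1/n$ about $w_*$. Let $\nu_n\ge0$ be a $2$-form on $Q$ of integral $1$ supported in $D_n$. Through (\ref{eq:coords}), the form $d\theta_i\wedge\nu_n$ is a closed compactly supported $3$-form on $\R\times Y$. It is Poincar\'e dual to $\pm[\mathsf b_i]=0$. So there is a compactly supported $2$-form $\eta_{i,n}$ with
\[d\eta_{i,n}=d\theta_i\wedge\nu_n.\]
The integral of $\eta_{i,n}$ over a current is an averaged linking number with $\mathsf b_i$. Modulo $\Z$, it can be computed inside the handle.

\begin{lemma}[Linking]\label{lem:linking}
Let $\tau\in(0,1)$ and let $\tilde\theta_i$ be the lift of $\theta_i$ with values in $(\tau-1,\tau]$. Let $\cC$ be a current between null-homologous orbit sets that misses $\theta_i^{-1}(\tau)\times D_n$. Then
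\[\int_{\cC}\eta_{i,n}\equiv\int_{\cC}\tilde\theta_i\,\nu_n\pmod{\Z}.\]
\end{lemma}

\begin{proof} The second locally finite homology of $\R\times Y$ is $H_1(Y)$, and $\cC$ represents zero in it. So $\cC=\partial W$ for a locally finite integral $3$-chain $W$. The form $\eta_{i,n}-\tilde\theta_i\nu_n$ has compact support. It is closed away from $\theta_i^{-1}(\tau)\times D_n$, across which it jumps by $\nu_n$. By Stokes' theorem, its integral over $\cC$ is, up to sign, the $\nu_n$-average of the intersection numbers of $W$ with the circles $\theta_i^{-1}(\tau)\times\{w\}$. These circles miss $\partial W$ for all $w\in D_n$. So the intersection numbers are all the same integer.
\end{proof}

\begin{proposition}[Clifford Inequality]\label{prop:clifford} Under the assumptions of this section, $2k\ell\le L$.
\end{proposition}

\begin{proof} For each large $n$, apply Proposition \ref{prop:moving} to $J_n$, the forms $\eta_{i,n}$ and the maps $p_i(h)=(e_i(h),w_*)$, written in the coordinates (\ref{eq:coords}). We obtain a current $\cC_n$ with
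\[(e_i(h_{i,n}),w_*)\in\cC_n\qquad\text{where}\qquad h_{i,n}=\int_{\cC_n}\eta_{i,n}.\]
By Lemma \ref{lem:genus} and (\ref{eq:genus}), its components have genus less than $g$. Let $Z$ be a limit as in Proposition \ref{prop:compact}. It suffices to show that $Z$ meets each $H_i\times\{w_*\}$ with total multiplicity at least $2$, since then $m\ge2k$.

Fix $i$. After passing to a subsequence, $e_i(h_{i,n})$ converges to a point $y_0\in\mathsf a_i$, and $(y_0,w_*)\in Z$. Suppose that this is the only intersection of $Z$ with $H_i\times\{w_*\}$ and that it has multiplicity $1$. Choose a closed disk $\Delta\subset\operatorname{int}H_i$ about $y_0$ such that $\theta_i(\Delta)$ lies in an arc $I\subset\R/\Z$ of length $1/8$. For a small disk $D$ about $w_*$, the divisor $Z$ misses $(H_i\setminus\operatorname{int}\Delta)\times D$ and has degree $1$ over $D$ in $\Delta\times D$. The same is then true of $\cC_n$ for large $n$.

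Choose $\tau\in(0,1)$ outside $I$. The form $\tilde\theta_i\nu_n$ is supported in $H_i\times D_n$, where $\cC_n$ is the graph of a map $D_n\to\Delta$. Its integral over $\cC_n$ is therefore an average of values of $\tilde\theta_i$ on $\Delta$. By Lemma \ref{lem:linking}, the number $h_{i,n}$ lies in $I$ modulo $\Z$. But $e_i(h_{i,n})\in\Delta$ for large $n$, so $\theta_i(e_i(h_{i,n}))$ also lies in $I$. This contradicts (\ref{eq:dodge}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:spectral}] Let $0<\ell<\ell(S)$. After a $C^\infty$-small conformal perturbation of $\lambda$, the surface $S$ is still a Liouville section with $\ell(S)>\ell$, while $c_\sigma$ and $\rot$ change arbitrarily little. So we may assume that $\lambda$ is non-degenerate. Choose $L$ as in Setup \ref{setup}, close enough to $c_\sigma(\lambda)$ that (\ref{eq:genus}) holds. By Lemma \ref{lem:avoid}, we may assume that $S$ misses the finitely many orbits of action less than $L$. Proposition \ref{prop:clifford} gives $2k\ell\le L$. Now let $L\to c_\sigma(\lambda)$ and $\ell\to\ell(S)$.
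\end{proof}

\section{The Weyl Law}

In this section, we prove Theorems \ref{thm:weyl} and \ref{thm:local}. From now on $\lambda$ and $\xi$ are arbitrary.

\subsection{Reduction To Torsion Chern Class} We remove the hypothesis on $c_1(\xi)$ by surgery along closed orbits. A section may pass arbitrarily close to these orbits, so the constants must not depend on the size of the surgery region.

\begin{lemma}[Surgery]\label{lem:surgery}
Let $\epsilon>0$. There is a finite union $B$ of closed orbits of $\lambda$, a closed connected contact manifold $(Y',\xi')$ containing $(Y\setminus B,\xi)$, a contact form $\lambda^+$ for $\xi'$ and a constant $C_0$ such that
\begin{itemize}
\item[(a)] $c_1(\xi')$ is torsion and $\vol(Y',\lambda^+)\le\vol(Y,\lambda)+\epsilon$.
\item[(b)] For each compact $K\subset Y\setminus B$, there is a contact form $\lambda_K\le\lambda^+$ for $\xi'$ that agrees with $\lambda$ near $K$ and has $\rot(\lambda_K)\le C_0$.
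\end{itemize}
\end{lemma}

\begin{proof} The class $c_1(\xi)$ is even, so we may choose $H$ with $c_1(\xi)+2\operatorname{PD}(H)=0$. By Theorem \ref{thm:ech}, non-degenerate approximations of $\lambda$ have orbit sets of bounded action in the class $H$. By the Arzel\`a--Ascoli theorem, $\lambda$ also has an orbit set in this class. Hence there are simple orbits $\gamma_1,\dots,\gamma_q$ whose rational homology classes are independent and span a space containing the dual of $c_1(\xi)$. Let $B$ be their union.

\vspace{3pt}

{\bf Construction.} Near $\gamma_i$ there are coordinates $(t,z)\in\R/\Z\times\mathbb C$ in which
\[\lambda=f\cdot\lambda_0,\qquad\lambda_0=T_i\,dt+\mu\,d\vartheta,\qquad\mu=\pi|z|^2,\qquad z=|z|e^{2\pi i\vartheta},\]
where $T_i$ is the period, and $f=1$ and $df=0$ along $\gamma_i$ \cite[\S2]{HWZ}. Extend $f$ to a positive function on $Y$, and extend $\lambda_0$ as $\lambda/f$.

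Fix a large integer $n$. Enlarge each end of $Y\setminus B$ by letting $\mu$ decrease to $-T_i/n$. On the new boundary torus, $\lambda_0$ vanishes on the circles tangent to $\partial_t+n\partial_\vartheta$. Collapsing these circles is a contact cut \cite{Lerman}. It gives a closed manifold $Y'$ on which $\lambda_0$ is a contact form, with kernel $\xi'$. The added solid tori have total volume $\sum T_i^2/n$, which we make less than $\epsilon/2$.

The class $c_1(\xi')$ vanishes rationally on $Y\setminus B$. So its dual is a rational combination of the cores of the added solid tori. Since the $\gamma_i$ are independent, their meridians are rationally null-homologous in $Y\setminus B$. In $Y'$, each $t$-circle is homologous to $-n$ times a meridian. So the cores are rationally null-homologous, and $c_1(\xi')$ is torsion.

Extend $f$ continuously to $Y'$ by the value $1$. Choose a smooth function $f^+>f$ so close to $f$ that $\lambda^+=f^+\lambda_0$ satisfies (a). Fix a cutoff function $\chi$ that vanishes on $(-\infty,1]$ and equals $1$ on $[2,\infty)$, and let
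\[f_\delta=1+\chi(\mu/\delta)(f-1)\]
near $B$, with $f_\delta=f$ elsewhere. This is a smooth function on $Y'$, and $f_\delta\to f$ uniformly as $\delta\to0$. We take $\lambda_K=f_\delta\lambda_0$ for small $\delta$. It remains to bound $\rot(f_\delta\lambda_0)$ independently of $\delta$.

\vspace{3pt}

{\bf Rotation Bound.} The added solid tori are invariant, and the flow on them is independent of $\delta$. Since $f-1=O(|z|^2)$, the functions $f_\delta$ are bounded in $C^2(Y)$. So the corresponding Reeb fields on $Y$ are bounded in $C^1$ and tangent to $B$. In particular $\dot z=O(|z|)$, and $\dot t,\dot\vartheta$ and $\dot\mu$ are uniformly bounded. A trajectory of length at most $1$ thus either stays in a coordinate tube or stays a definite distance from $B$. In the second case, it is independent of $\delta$ for small $\delta$.

In the first case, we compare three reference directions in $\xi$. By the $C^1$ bound, the linearized flow turns vectors by a bounded angle relative to the lift of the real direction in the $z$-plane. The radial direction $\partial_\mu$ turns relative to that direction by a bounded angle, since $\dot\vartheta$ is bounded. Finally, the angle between $\partial_\mu$ and the reference directions of $Y'$ is a smooth circle-valued function of $(t,\vartheta,\mu)$, including at $\mu=0$. So its change along the trajectory is bounded. Changing the metric alters an angle measured from a given direction by less than $\pi$. This proves (b).
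\end{proof}

\subsection{Upper Bound} We can now bound the return time of any Liouville section.

\begin{proposition}[Upper Bound]\label{prop:upper}
For each $\epsilon>0$ there is a $g_0$ such that every Liouville section or connected Legendrian graph $X\subset Y$ of genus $g\ge g_0$ satisfies
\[2g\cdot\ell(X)^2\le\vol(Y,\lambda)+2\epsilon.\]
\end{proposition}

\begin{proof} By Lemma \ref{lem:ribbon}, it suffices to treat a Liouville section $S$. Apply Lemma \ref{lem:surgery}. Let $\sigma_k\in ECH(Y',\xi',0)$ be as in Theorem \ref{thm:ech}, and write $c_k=c_{\sigma_k}(\lambda^+)$. For large $g$, let $k=k(g)$ be the largest integer with
\[g>k+1+b_1(Y')+C_0c_k.\]
Since $c_k=O(\sqrt k)$, we have $k/g\to1$.

Let $0<\ell<\ell(S)$. By Lemma \ref{lem:avoid}, we may assume that $S$ misses $B$. Then so does the compact set $K=\bigcup_{0\le t\le\ell}\phi^t(S)$. Thus $S$ is a Liouville section in $(Y',\lambda_K)$ with no chord of length at most $\ell$. Theorem \ref{thm:spectral} gives $2k\ell\le c_{\sigma_k}(\lambda_K)\le c_k$. Hence
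\[2g\ell^2\le\frac gk\cdot\frac{c_k^2}{2k}.\]
The right side depends only on $g$, and it converges to $\vol(Y',\lambda^+)\le\vol(Y,\lambda)+\epsilon$.
\end{proof}

\subsection{Lattice Graphs} The matching lower bound is an explicit construction.

\begin{proposition}[Lower Bound]\label{prop:lower}
Any non-empty connected open set $V$ of finite volume in a contact $3$-manifold satisfies
\[\liminf_{g\to\infty}2g\cdot\ell_g(V,\lambda)^2\ge\vol(V,\lambda).\]
\end{proposition}

\begin{proof} Consider $\R^3$ with the form $dz-y\,dx$. Given $\ell>0$, let $\delta=\sqrt\ell$. Let $\mathbb L$ be the graph with vertex set $\delta\Z\times\delta\Z\times\ell\Z$ and with straight edges joining
\[(x,y,z)\quad\text{to}\quad(x,y+\delta,z)\qquad\text{and}\qquad(x,y,z)\quad\text{to}\quad(x+\delta,y,z+y\delta).\]
This graph is Legendrian. A vertical line that meets it does so in a coset of $\ell\Z$, so it has no chord shorter than $\ell$. The lift of a loop around a square of the planar grid changes $z$ by $\pm\ell$.

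Fix a closed coordinate cube $P$ and consider the subgraph spanned by the vertices in $P$. By the last observation, all vertices at distance at least $C\delta$ from $\partial P$ lie in one component $\Gamma_P$, where $C$ depends only on $P$. Up to errors of $o(\ell^{-2})$, this component has $\vol(P)/\ell^2$ vertices and twice as many edges. It has $o(\ell^{-2})$ vertices of valence less than $4$.

At each vertex of valence $4$, the boundary of the thickened graph turns through a right angle, always in the same sense. So it spirals around a square, and cannot close up without meeting a vertex of smaller valence. Thus there are $o(\ell^{-2})$ boundary components. By Euler's formula,
\[2\operatorname{genus}(\Gamma_P)=(\vol(P)+o(1))\cdot\ell^{-2}.\]

Now choose disjoint closed cubes $P_1,\dots,P_q\subset V$ in strict Darboux charts, with total volume at least $\vol(V)-\epsilon$. Their complement in $V$ is connected. Choose disjoint embedded Legendrian arcs in this complement that join $P_i$ to $P_{i+1}$ for $i<q$. We require each arc to end in the interiors of faces $y=\text{const}$ and to be parallel to the $y$-axis near its ends.

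For small $\ell$, move the arcs by a $C^\infty$-small contact isotopy that is a translation in $x$ and $z$ near each endpoint, so that their ends lie on lines of $\mathbb L$. Prolong them along these lines to the graphs $\Gamma_{P_i}$. The union $\Gamma$ is a connected Legendrian graph, and its genus is the sum of the genera of the $\Gamma_{P_i}$.

In a fixed neighborhood of each cube, $\Gamma$ is contained in $\mathbb L$. Elsewhere, it is a small perturbation of fixed embedded arcs transverse to $R$. So $\ell(\Gamma)\ge\ell$ for all small $\ell$. Given a large $g$, choose $\ell$ with $2g\ell^2=\vol(V)-2\epsilon$. Then $\Gamma$ has genus at least $g$, and the result follows.
\end{proof}

\subsection{Proofs Of The Main Results} Theorem \ref{thm:weyl} is the combination of Propositions \ref{prop:upper} and \ref{prop:lower}. We finish with the local version.

\begin{proof}[Proof of Theorem \ref{thm:local}] The lower bound is Proposition \ref{prop:lower}. For the upper bound, choose a compact connected submanifold $N\subset M$ whose interior contains $\bar V$, and let $Y$ be its double. Since $Y$ is parallelizable and retracts onto $N$, the co-oriented plane field $\xi$ extends to $Y$. By the relative existence theorem \cite[Thm.~1.1]{BEM}, there is a contact structure on $Y$ that agrees with $\xi$ near $\bar V$.

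Choose a contact form $\tilde\lambda$ for it that agrees with $\lambda$ near $\bar V$ and is so small elsewhere that $\vol(Y,\tilde\lambda)\le\vol(V,\lambda)+\epsilon$. By Proposition \ref{prop:upper}, every connected Legendrian graph in $V$ of genus at least $g$ has a $\tilde\lambda$-chord whose length $T$ satisfies $2gT^2\le\vol(V,\lambda)+3\epsilon$, provided that $g$ is large. For large $g$, such a chord is too short to leave the region where $\tilde\lambda=\lambda$. It is therefore a chord of $\lambda$. Since $\epsilon$ is arbitrary, this completes the proof.
\end{proof}

\end{document}
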